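\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[headings]{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\gL}{\Lambda}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\bn}{\mathbf n}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}

\title[The critical 3-D Ising model above a wall]{Exact decay exponent of correlations along a plus wall in the critical 3-D Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine a surface critical exponent of the three-dimensional Ising model. Consider the nearest-neighbor model on $\bbZ^3$ at its critical temperature, with all spins in the half-space $\{x_3\le 0\}$ fixed to $+1$. Bray and Moore predicted in 1977 that truncated correlations along such a wall have the exponent $\eta_\parallel=d+2$. We prove this for $d=3$: for distinct sites $x,y$ adjacent to the wall,
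$$c\,|x-y|^{-6}\le \av{\sigma_x;\sigma_y}\le C\,|x-y|^{-6}.$$
We also confirm two predictions of Fisher and de Gennes: a second plus wall at distance $L$ changes the surface magnetization by an amount of order $L^{-3}$, and the two walls attract with a force of order $L^{-3}$. The proofs use the bulk hyperscaling estimates obtained recently by Huang and by Li, Mei and Xia.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The Ising model is the basic lattice model of a uniaxial ferromagnet. Near its critical point it also describes binary mixtures, and a wall which prefers one of the two components is then represented by a boundary of plus spins (see \cite{Di} for a review).

Let us fix the notation. On $\bbZ^3$ we write $|x|$ for the maximum norm, $e_1,e_2,e_3$ for the coordinate vectors, and $x\sim y$ for nearest neighbors. Let $\gL_n(x):=\{y:|y-x|\le n\}$ and $\gL_n:=\gL_n(0)$. For a finite set $\gL\subset\bbZ^3$, and for $\sigma\in\{\pm1\}^{\bbZ^3}$ equal to $+1$ outside $\gL$, set
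\begin{equation}\label{def:mu}
\mu^+_\gL(\sigma):=\frac1{Z_\gL}\exp\Big(\beta\sum_{\{x,y\}:\,x\sim y}(\sigma_x\sigma_y-1)\Big),
\end{equation}
where $Z_\gL$ is the normalizing constant. Throughout the paper $\beta=\beta_c$ is the critical inverse temperature. Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved that there is then a unique Gibbs measure $\mu$. We denote its expectation by $\av{\cdot}$, so that $\av{\sigma_0}=0$. A semicolon denotes a covariance. The letters $c,C$ stand for positive absolute constants, which may change from line to line.

\subsection{The critical model in the bulk}
Define
\[
G(n):=\av{\sigma_0\sigma_{ne_1}},\quad \pi(n):=\mu^+_{\gL_n}(\sigma_0),\quad
\chi(n):=\sum_{x\in\gL_n}\av{\sigma_0\sigma_x},\quad \cB(n):=\sum_{x\in\gL_n}\av{\sigma_0\sigma_x}^2,
\]
where $\mu^+_{\gL_n}(\sigma_0)$ is the mean of $\sigma_0$. The infrared bound \cite{FSS} gives $G(n)\le C/n$. One expects $G(n)=n^{-1-\eta+o(1)}$ with $\eta\approx0.036$, and no closed formula for $\eta$ is known. By the inequalities of Messager and Miracle-Sol\'e \cite{MMS}, $G$ is nonincreasing and
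\begin{equation}\label{eq:mms}
G(\|x\|_1)\le\av{\sigma_0\sigma_x}\le G(|x|).
\end{equation}
Aizenman and Duminil-Copin \cite[Theorem 5.6]{AD} showed that
\begin{equation}\label{eq:sliding}
n^{-2}\chi(n)\le Ck^{-2}\chi(k)\qquad\text{for }1\le k\le n.
\end{equation}
More recently, Pei \cite{Pe} proved that $\pi(n)$ decays polynomially, and the following hyperscaling estimates were established.

\begin{theorema}[Huang \cite{Hu}; Li, Mei and Xia \cite{LMX}]\label{th:bulk}
There is a constant $C_0>1$ such that for all $n\ge1$,
\begin{equation}\label{eq:hyper}
\cB(n)\le C_0\,n^3G(n)^2,\qquad \pi(n)\le C_0\sqrt{G(n)},
\end{equation}
and, for every event $E$ which depends only on the spins in $\gL_n$,
\begin{equation}\label{eq:mixing}
\mu^+_{\gL_{4n}}(E)\le C_0\,\mu(E).
\end{equation}
\end{theorema}

We quote all three estimates from \cite{LMX}. The bound on $\cB$ is inequality (UB) of that paper, where it is credited to \cite[Theorem 5.1]{Hu}, with \cite[Theorem 2.11]{CLMX} as a second source. Given (UB), the bound on $\pi$ is \cite[Proposition 1.3]{LMX}, and \eqref{eq:mixing} is \cite[Proposition 3.1, (3.10)]{LMX} with $s=L=n$. These works are recent preprints. Theorem \ref{th:bulk} is our only input from them, and we do not reprove it.

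\subsection{The critical model above a wall}
For any $A\subset\bbZ^3$, the model with the spins of $A$ pinned to $+1$ is
\[
\mu^A:=\lim_{N\to\infty}\mu^+_{\gL_N\setminus A}.
\]
The limit exists by monotonicity and does not depend on the exhausting sequence (see \cite[Chapter 3]{FV}). We have $\mu^\emptyset=\mu$, and $\mu^{A\cup B}=\mu^A(\,\cdot\mid\sigma\equiv+1\text{ on }B)$ for finite $B$. We write $\av{\cdot}^A$ for the expectation, and
\[
m_A(x):=\av{\sigma_x}^A,\qquad g_A(x,y):=\av{\sigma_x;\sigma_y}^A .
\]
The wall is the set $W:=\{x\in\bbZ^3:x_3\le0\}$, and $o:=e_3$ is a site adjacent to it. Thus $\mu^W$ is the semi-infinite Ising model with surface field $\beta_c$.

Critical behavior in a surface field is called the \emph{normal transition}. In dimension $d$, its exponent $\eta_\parallel$ is defined by the decay $|x|^{-(d-2+\eta_\parallel)}$ of truncated correlations parallel to the wall. Bray and Moore \cite{BM} argued that this transition is equivalent to the \emph{extraordinary transition}, at which the surface orders spontaneously (see also \cite{BD}). They predicted that
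\begin{equation}\label{eq:BM}
\eta_\parallel=d+2\qquad\text{for }d\le4 .
\end{equation}
Later, Burkhardt and Cardy \cite{BC} and Cardy \cite{Ca} explained this value by identifying the leading perturbation of the surface with a displacement of the wall. For $d=2$, the prediction agrees with the exact solution of McCoy and Wu \cite{MW}.

For $d\ge3$, Fr\"ohlich and Pfister \cite{FP} studied the free energy and the Gibbs states of the semi-infinite model. Ge, Li, Mei and Xia \cite{GLMX} proved that, in zero field, its truncated correlations decay exponentially away from the critical lines. At the critical point in $d=3$, the GHS inequality \cite{GHS} gives $g_W(x,y)\le\av{\sigma_x\sigma_y}$. We know of no better upper bound in the literature. This one cannot give an exponent larger than $3/2$, by \eqref{eq:hyper} and $\cB(n)\ge1$, whereas \eqref{eq:BM} asks for the exponent $6$.

\subsection{Correlations along the wall}
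Our main result is \eqref{eq:BM} for the three-dimensional model with a plus wall. The bounds hold up to constants at all distances.

\begin{theorem}\label{th:parallel}
There are constants $c,C>0$ such that, for all nonzero $x\in\bbZ^2\times\{0\}$:
\begin{enumerate}[(i)]
\item\label{upper} $g_W(o,o+x)\le C|x|^{-6}$;
\item\label{lower} $g_W(o,o+x)\ge c\,|x|^{-6}$.
\end{enumerate}
In particular, $\eta_\parallel$ exists and is equal to $5$.
\end{theorem}

We do not assume that $\eta$ or a scaling limit exists. The same decay holds at any fixed heights, for stronger surface fields, and for walls of bounded roughness (see Remark \ref{rem:variants}).

\subsection{Behavior in the perpendicular direction}
Now add a second plus wall $U_L:=\{x:x_3>L\}$. Its effect on the surface magnetization is
\[
\delta(L):=m_{W\cup U_L}(o)-m_W(o).
\]
Let $S_{N,L}:=\{-N,\dots,N\}^2\times\{1,\dots,L\}$, and define the free energies of the slab and of the bulk by
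\[
f_L:=\lim_{N\to\infty}\frac{\log Z_{S_{N,L}}}{(2N+1)^2},\qquad f:=\lim_{N\to\infty}\frac{\log Z_{\gL_N}}{|\gL_N|}.
\]
The \emph{critical Casimir force} per unit area is $\cF(L):=f_L-f_{L-1}-f$. A negative value means that the walls attract. Fisher and de Gennes \cite{FdG} predicted that both $\delta(L)$ and $\cF(L)$ are of order $L^{-d}$. For exact results in the plane, see \cite{AF}.

\begin{theorem}\label{th:casimir}
There are constants $c,C>0$ such that for all $L\ge2$,
\[
cL^{-3}\le\delta(L)\le CL^{-3}\qquad\text{and}\qquad cL^{-3}\le-\cF(L)\le CL^{-3}.
\]
\end{theorem}

The lower bounds in both theorems come from an estimate of the correlation between a surface spin and a bulk spin.

\begin{proposition}\label{prop:perp}
There are constants $c,C>0$ such that for all $y\notin W$ with $|y_1|,|y_2|\le y_3$,
\[
c\,y_3^{-3}\sqrt{G(y_3)}\le g_W(o,y)\le C\,y_3^{-3}\sqrt{G(y_3)} .
\]
\end{proposition}

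Hence, if $\eta$ exists, then $g_W(o,ze_3)=z^{-1-\eta_\perp+o(1)}$ with $\eta_\perp=(5+\eta)/2$.

\subsection{Open problems and heuristic arguments}
\emph{Other surfaces.} Our proof uses monotonicity in the pinned set. It does not cover surface fields smaller than $\beta_c$, or a surface which orders spontaneously. The exponent $6$ is predicted in both cases, and also for the energy correlation along a free surface \cite{BC}.

\emph{Uniformity in the height.} When $|x-y|\ge x_3+y_3$, we expect $g_W(x,y)$ to be of order $m_W(x)m_W(y)(x_3y_3)^3|x-y|^{-6}$, uniformly in the heights. We do not prove this.

\emph{Why the exponent is $6$.} The following is a lattice form of the displacement argument of \cite{BC}. Take two cubes of plus spins whose sides and mutual distance are of order $L$. By \eqref{eq:mixing}, their interaction free energy is bounded. Now build each cube one site at a time, filling the layers from the bottom up. The interaction becomes a sum of order $L^3\cdot L^3$ nonnegative terms. Each term is comparable to the truncated correlation of two spins, one on the top face of each unfinished cube. So a typical term is $O(L^{-6})$.

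This does not yet bound the correlation along a flat wall, since the two faces are coplanar in only a fraction $1/L$ of the terms. The main step is to show that the terms vary slowly when one cube is moved relative to the other.

\subsection{Outline of the paper}
We prove Theorem \ref{th:parallel}-\eqref{upper} in Section \ref{sec:upper}, where \eqref{eq:mixing} is the only part of Theorem \ref{th:bulk} that is needed. Section \ref{sec:lower} contains the proofs of Proposition \ref{prop:perp} and Theorem \ref{th:parallel}-\eqref{lower}. Theorem \ref{th:casimir} is deduced in Section \ref{sec:casimir}.

\section{Theorem \ref{th:parallel}-(i): upper bound along the wall}\label{sec:upper}

\subsection{Influence and monotonicity}
We use the FKG, Griffiths and GHS inequalities freely. They hold in finite volume with nonnegative fields, and pass to the limit $\mu^A$. The \emph{influence} of a set $B$ on the site $x$, in the presence of $A$, is
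\[
I_A(x;B):=m_{A\cup B}(x)-m_A(x).
\]
Let $\kappa:=\frac12(\tanh6\beta-\tanh4\beta)>0$.

\begin{lemma}\label{lem:influence}
Let $A,B\subset\bbZ^3$ and $x,y\in\bbZ^3$.
\begin{enumerate}[(a)]
\item The quantities $g_A(x,y)$ and $I_A(x;B)$ lie in $[0,1]$ and are nonincreasing in $A$. Moreover, $I_A(x;B)$ is nondecreasing in $B$.
\item We have $\frac12g_A(x,y)\le I_A(x;\{y\})\le g_A(x,y)$.
\item Let $x'\sim x$. If $x\notin A\cup B$, then $I_A(x;B)\ge\kappa I_A(x';B)$. If $x\notin A\cup\{y\}$, then $g_A(x,y)\ge\kappa\, g_A(x',y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nonnegativity and monotonicity in $B$ follow from the FKG inequality. By the GHS inequality, all second derivatives of a magnetization with respect to nonnegative fields are nonpositive. Pinning a spin amounts to sending its field to $+\infty$, so this gives monotonicity in $A$.

Conditioning on $\sigma_y=+1$ gives
\begin{equation}\label{eq:onesite}
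I_A(x;\{y\})=\frac{g_A(x,y)}{1+m_A(y)},
\end{equation}
and (b) follows because $0\le m_A(y)\le1$.

For (c), the conditional mean of $\sigma_x$ given all other spins is $\tanh(\beta\sum_{w\sim x}\sigma_w)$, under both $\mu^A$ and $\mu^{A\cup B}$. It grows by at least $2\kappa$ when one neighbor changes from $-1$ to $+1$. Hence $\tanh(\beta\sum_{w\sim x}\sigma_w)-\kappa\sigma_{x'}$ is an increasing function. Since $\mu^{A\cup B}$ dominates $\mu^A$, we get the first claim. The second is the case $B=\{y\}$, by \eqref{eq:onesite}.
\end{proof}

\subsection{Building a cube site by site}
For a finite set $A$ and any set $B$, define the interaction
\[
\Phi(A,B):=\log\frac{\mu^B(\sigma\equiv+1\text{ on }A)}{\mu(\sigma\equiv+1\text{ on }A)}.
\]
It is symmetric when both sets are finite. By the FKG inequality it is nonnegative and nondecreasing in $B$. Thus \eqref{eq:mixing} gives, for $r\ge1$,
\begin{equation}\label{eq:Phi}
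0\le\Phi(A,B)\le\log C_0\qquad\text{if }A\subset\gL_r\text{ and }B\cap\gL_{4r}=\emptyset .
\end{equation}
Adding one site to $A$ changes the interaction by
\begin{equation}\label{eq:increment}
\Phi(A\cup\{u\},B)-\Phi(A,B)=\log\frac{1+m_{A\cup B}(u)}{1+m_A(u)}\in\big[\tfrac12I_A(u;B),\,I_A(u;B)\big].
\end{equation}
Enumerate $A=\{u_1,u_2,\dots\}$ and put $A_i:=\{u_1,\dots,u_{i-1}\}$. Summing \eqref{eq:increment}, we obtain
\begin{equation}\label{eq:sum1}
\sum_iI_{A_i}(u_i;B)\le2\,\Phi(A,B).
\end{equation}
If $B=\{v_1,v_2,\dots\}$ is finite and $B_j:=\{v_1,\dots,v_{j-1}\}$, then $I_{A_i}(u_i;B)=\sum_jI_{A_i\cup B_j}(u_i;\{v_j\})$. By Lemma \ref{lem:influence}(b),
\begin{equation}\label{eq:sum2}
\sum_{i,j}g_{A_i\cup B_j}(u_i,v_j)\le4\,\Phi(A,B).
\end{equation}

We compare the sets $A_i$ with one fixed shape. For an integer $L\ge1$, a site $u$ and a unit vector $\bn\in\bbR^3$, let
\[
Q_L(u,\bn):=\{w\in\gL_L(u):(w-u)\cdot\bn\le0\}\setminus\{u\}.
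\]
This is a half-box, with the center $u$ of its face removed. If $2r\le L$ and a box $A$ of radius $r$ is enumerated in nondecreasing order of $w\cdot\bn$, then
\begin{equation}\label{eq:inclusion}
A_i\subset Q_L(u_i,\bn)\qquad\text{for every }i .
\end{equation}

\begin{lemma}\label{lem:first}
For all $L$, $u$, $\bn$ and all $B\subset\gL_{3L}(u)^\complement$, we have $I_{Q_L(u,\bn)}(u;B)\le CL^{-3}$. Consequently, for every nonempty set $B$ with $0\notin B$,
\begin{equation}\label{eq:far}
I_W(o;B)\le C\dist(0,B)^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to bound $D:=I_{Q_L(u,\bn)}(u;\gL_{3L}(u)^\complement)$ for $L\ge2$. Note that $D$ does not depend on $u$. Let $r:=\lfloor L/2\rfloor$ and enumerate $A=\gL_r$ as in \eqref{eq:inclusion}. For every $i$ we have $\gL_{4r}\subset\gL_{3L}(u_i)$, so Lemma \ref{lem:influence}(a) gives $I_{A_i}(u_i;\gL_{4r}^\complement)\ge D$. Since $|\gL_r|\ge L^3$, it follows from \eqref{eq:sum1} and \eqref{eq:Phi} that $L^3D\le2\log C_0$.

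For \eqref{eq:far} we may assume $\dist(0,B)\ge4$. Let $L$ be the largest integer with $3L<\dist(0,B)$. The set $W':=W\setminus\{0\}$ contains $Q_L(0,e_3)$. By Lemma \ref{lem:influence}(a) and (c),
\[
\kappa I_W(o;B)\le\kappa I_{W'}(o;B)\le I_{W'}(0;B)\le I_{Q_L(0,e_3)}(0;B)\le CL^{-3}.\qedhere
\]
\end{proof}

For $x\in\bbZ^3$ with $|x|\ge6L$, and unit vectors $\bn,\bn'$, define
\[
\gamma_L(x)=\gamma_L(x;\bn,\bn'):=g_{Q_L(0,\bn)\cup Q_L(x,\bn')}(0,x).
\]
We omit $\bn,\bn'$ from the notation. No constant will depend on them.

\begin{lemma}\label{lem:average}
Let $|x|\ge18L$, and let $r$ be an integer with $1\le r\le L/2$. Then there is $y\in\gL_{2r}(x)$ with $\gamma_L(y)\le Cr^{-6}$.
\end{lemma}

\begin{proof}
Enumerate $A=\gL_r$ in nondecreasing order of $w\cdot\bn$, and $B=\gL_r(x)$ in nondecreasing order of $w\cdot\bn'$. By \eqref{eq:inclusion}, Lemma \ref{lem:influence}(a) and translation invariance,
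\[
g_{A_i\cup B_j}(u_i,v_j)\ge\gamma_L(v_j-u_i).
\]
Hence \eqref{eq:sum2} and \eqref{eq:Phi} give $\sum_{i,j}\gamma_L(v_j-u_i)\le4\log C_0$. The sum has $(2r+1)^6$ terms, and every $v_j-u_i$ lies in $\gL_{2r}(x)$.
\end{proof}

\subsection{Moving one half-box relative to the other}
The measure which defines $\gamma_L(x)$ depends on $x$. To study this dependence, we pass to a correlation in the fixed measure $\mu$. For finite $A$, let
\[
F_A:=\frac{\ind_{\{\sigma\equiv+1\text{ on }A\}}}{\mu(\sigma\equiv+1\text{ on }A)},\qquad\text{so that}\qquad\av{F_AF_B}=e^{\Phi(A,B)} .
\]
With $L$ fixed, set
\[
X_{u,\bn}:=F_{Q_L(u,\bn)\cup\{u\}}-F_{Q_L(u,\bn)},\qquad\Gamma_L(x)=\Gamma_L(x;\bn,\bn'):=\av{X_{0,\bn}X_{x,\bn'}} .
\]
The function $X_{u,\bn}$ depends only on the spins in $\gL_L(u)$. A lattice symmetry $\rho$ with linear part $R$ maps it to $X_{\rho u,R\bn}$.

\begin{lemma}\label{lem:compare}
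For $|x|\ge6L$ we have $\frac14\gamma_L(x)\le\Gamma_L(x)\le C\big(\gamma_L(x)+L^{-6}\big)$.
\end{lemma}

\begin{proof}
Write $Q_0:=Q_L(0,\bn)$, $Q_1:=Q_0\cup\{0\}$, $Q'_0:=Q_L(x,\bn')$ and $Q_1':=Q_0'\cup\{x\}$. Let $\Phi_{ij}:=\Phi(Q_i,Q'_j)$ and
\[
a:=\Phi_{10}-\Phi_{00},\qquad b:=\Phi_{01}-\Phi_{00},\qquad q:=\Phi_{11}-\Phi_{10}-\Phi_{01}+\Phi_{00}.
\]
Expanding the product,
\begin{equation}\label{eq:expand}
\Gamma_L(x)=e^{\Phi_{11}}-e^{\Phi_{10}}-e^{\Phi_{01}}+e^{\Phi_{00}}
=e^{\Phi_{00}}\Big((e^a-1)(e^b-1)+e^{a+b}(e^q-1)\Big).
\end{equation}
By \eqref{eq:increment}, the symmetry of $\Phi$ and Lemma \ref{lem:first}, we have $0\le a,b\le CL^{-3}$. Applying \eqref{eq:increment} twice and then Lemma \ref{lem:influence}(b), we get
\[
q=\log\frac{1+m_{Q_0\cup Q_1'}(0)}{1+m_{Q_0\cup Q_0'}(0)}\in\big[\tfrac14\gamma_L(x),\,\gamma_L(x)\big].
\]
Since $\Phi_{00}\ge0$ and $t\le e^t-1\le te^t$ for $t\ge0$, \eqref{eq:expand} yields
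\[
q\le\Gamma_L(x)\le e^{\Phi_{11}}(ab+q).
\]
Finally, $Q_1\subset\gL_L$ and $Q'_1\cap\gL_{4L}=\emptyset$, so $e^{\Phi_{11}}\le C_0$ by \eqref{eq:Phi}.
\end{proof}

Let
\[
N_L:=\sup\big\{\Gamma_L(y;\bn,\bn'):\ |y|\ge6L,\ \bn,\bn'\text{ unit vectors}\big\},
\]
which is finite by Lemma \ref{lem:compare}. The next lemma is a gradient estimate derived from reflection positivity, like the one for the spin two-point function in \cite[Section 5]{AD}. We use diagonal reflections to control the transverse directions.

\begin{lemma}\label{lem:gradient}
If $|x|\ge18L$ and $y\in\gL_L(x)$, then $|\Gamma_L(y)-\Gamma_L(x)|\le6\,|y-x|\,N_L/L$.
\end{lemma}

\begin{proof}
Applying a lattice symmetry, which only changes $\bn$ and $\bn'$, we may assume that $x_1=|x|$ and $x_2,x_3\ge0$. Fix $e\in\{e_1,\,e_1+e_2,\,e_1+e_3\}$ and let $p(w):=(w\cdot e)/(e\cdot e)$. Then $p(e)=1$, and $|p|\le L$ on $\gL_L$. We first show that
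\begin{equation}\label{eq:step}
|\Gamma_L(w+e)-\Gamma_L(w)|\le N_L/L\qquad\text{whenever }p(w)\ge7L .
\end{equation}

For $j\in\frac12\bbZ$, the reflection $\vartheta_j(w):=w-2(p(w)-j)e$ is a lattice symmetry. The measure $\mu$ is reflection positive for $\vartheta_j$, that is, $\av{F\,\vartheta_jF}\ge0$ for every real local function $F$ of the spins in $\{p\ge j\}$. If the plane $\{p=j\}$ contains lattice sites, this follows from the Markov property, since no edge joins the two open half-spaces. Otherwise $e=e_1$, and this is the usual reflection positivity through edges \cite{FILS}. Both arguments apply in finite volumes invariant under $\vartheta_j$, and pass to the limit.

Put $\vartheta:=\vartheta_{3L}$. The form $(F,F'):=\av{(\vartheta F)F'}$ on local functions of the spins in $\{p\ge3L\}$ defines a Hilbert space. Translation by $e$ acts on it as a symmetric operator $T$. We have $(F,TF)=\av{F\,\vartheta_{3L-1/2}F}\ge0$. Moreover $(F,T^kF)$ is bounded in $k$, so repeated use of the Cauchy--Schwarz inequality shows that $T$ is a contraction. Hence $0\le T\le1$, and
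\[
\|T^L(1-T)\|\le\max_{0\le t\le1}t^L(1-t)\le1/L .
\]
If $p(w)\ge7L$, then $Y:=\vartheta X_{0,\bn}$ and $Y':=X_{w-Le,\bn'}$ depend only on spins in $\{p\ge5L\}$, and
\[
\Gamma_L(w)-\Gamma_L(w+e)=\big(Y,\,T^L(1-T)Y'\big).
\]
Each of $(Y,Y)$ and $(Y',Y')$ is the expectation of a product of two functions of the form $X_{u,\bn''}$. Their centers differ by $6Le$ in the first case and by $2(p(w)-4L)e$ in the second. Both vectors have norm at least $6L$. So $(Y,Y)\le N_L$ and $(Y',Y')\le N_L$, which proves \eqref{eq:step}.

For each of the three choices of $e$, we have $p\ge7L$ on $\gL_{2L}(x)$. Let $w\in\gL_L(x)$ and $i\in\{2,3\}$. Applying \eqref{eq:step} at the point $w-e_1$, once with $e=e_1$ and once with $e=e_1+e_i$, we get $|\Gamma_L(w+e_i)-\Gamma_L(w)|\le2N_L/L$. For $i=1$ this bound is contained in \eqref{eq:step}. It remains to join $x$ to $y$ by a path of at most $3|y-x|$ steps in $\gL_L(x)$.
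\end{proof}

\subsection{Proof of Theorem \ref{th:parallel}-(i)}
Define
\[
\gamma^*(L):=\sup\big\{\gamma_L(x;\bn,\bn'):\ |x|\ge18L,\ \bn,\bn'\text{ unit vectors}\big\}\le1 .
\]
Let $L=3\ell$ and $1\le r\le\ell$. If $|y|\ge6L=18\ell$, then $\gamma_L(y)\le\gamma_\ell(y)\le\gamma^*(\ell)$ by Lemma \ref{lem:influence}(a). Therefore, by Lemma \ref{lem:compare},
\[
N_L\le C\big(\gamma^*(\ell)+L^{-6}\big).
\]
Now let $|x|\ge18L$, and take $y$ from Lemma \ref{lem:average}. By Lemmas \ref{lem:compare} and \ref{lem:gradient},
\[
\tfrac14\gamma_L(x)\le\Gamma_L(x)\le\Gamma_L(y)+\frac{12r}{L}N_L\le Cr^{-6}+\frac{12r}{L}N_L .
\]
Combining the last two displays, we find a constant $C_1\ge1$ such that
\begin{equation}\label{eq:recursion}
\gamma^*(3\ell)\le C_1r^{-6}+C_1\frac r\ell\,\gamma^*(\ell)\qquad\text{for all integers }1\le r\le\ell .
\end{equation}
Set $\varepsilon:=3^{-6}/(2C_1)$. For $\ell\ge1/\varepsilon$, we take $r=\lfloor\varepsilon\ell\rfloor\ge\varepsilon\ell/2$ in \eqref{eq:recursion} and obtain
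\[
(3\ell)^6\gamma^*(3\ell)\le C_1(6/\varepsilon)^6+\tfrac12\,\ell^6\gamma^*(\ell).
\]
By induction, $\gamma^*(L)\le CL^{-6}$ whenever $L$ is a power of $3$.

Let $x\in\bbZ^2\times\{0\}$. We may assume that $|x|\ge18$. Let $L$ be the power of $3$ with $18L\le|x|<54L$. The set $W':=W\setminus\{0,x\}$ contains $Q_L(0,e_3)\cup Q_L(x,e_3)$. By Lemma \ref{lem:influence}(a) and (c),
\begin{equation}\label{eq:final}
\kappa^2g_W(o,o+x)\le\kappa^2g_{W'}(o,o+x)\le g_{W'}(0,x)\le\gamma^*(L)\le C|x|^{-6}.
\end{equation}
This is the desired bound. \qed

\section{Theorem \ref{th:parallel}-(ii): lower bound along the wall}\label{sec:lower}

Raising the wall increases the magnetization far above it by a known amount. We split this increase into the contributions of single sites, which bounds $g_W(o,y)$ from below on average. A Harnack-type inequality then gives the bound at every point. We write $m(z):=m_W(ze_3)$ for the magnetization profile.

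\begin{lemma}\label{lem:regular}
For $1\le k\le n$, we have
\begin{equation}\label{eq:regular}
G(2n)\ge c\,G(n)\qquad\text{and}\qquad G(n)\le C\,\frac kn\,G(k).
\end{equation}
Moreover, there is an integer $K\ge2$ such that $m(L)-m(KL)\ge c\sqrt{G(L)}$ for all $L\ge1$.
\end{lemma}

\begin{proof}
By \eqref{eq:mms}, $\av{\sigma_0\sigma_x}\ge G(n)$ on $\gL_{\lfloor n/3\rfloor}$, and this box has at least $(n/3)^3$ sites. Hence
\[
(n/3)^3G(n)^2\le\cB(2n)\qquad\text{and}\qquad(n/3)^3G(n)\le\chi(n).
\]
The first inequality and \eqref{eq:hyper} give $G(2n)\ge cG(n)$. The Cauchy--Schwarz inequality and \eqref{eq:hyper} give $\chi(k)\le Ck^3G(k)$. Inserting the two bounds on $\chi$ in \eqref{eq:sliding} completes the proof of \eqref{eq:regular}.

Following Tasaki \cite{Ta}, pin the plane $\{x_3=0\}$ and the complement of a large box. This increases the correlation between the spins at $\pm Le_3$ and makes them independent. So $m(L)^2\ge G(2L)\ge cG(L)$. On the other hand, by \eqref{eq:hyper} and \eqref{eq:regular},
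\[
m(KL)\le\pi(KL-1)\le C\sqrt{G(L)/K}.
\]
The last claim follows by taking $K$ large.
\end{proof}

\begin{lemma}\label{lem:probe}
Let $y_3\ge4$, and let $B_y:=\gL_{\lfloor y_3/2\rfloor}(y)$. Then
\[
g_W(o,y)\le C\sqrt{G(y_3)}\;I_W(o;B_y)\qquad\text{and}\qquad g_W(o,y)\le C\sqrt{G(y_3)}\;|y|^{-3}.
\]
\end{lemma}

\begin{proof}
The box $B_y$ is disjoint from $W\cup\{o\}$. Let $r:=\lfloor y_3/2\rfloor-1\ge y_3/8$, and let $\varphi$ be the conditional mean of $\sigma_y$ given the spins outside $\gL_r(y)$. It is a function of the spins in $B_y$, and $|\varphi|\le\pi(r)$. Let $\psi$ be the conditional mean of $\sigma_o$ under $\mu^W$, given the spins in $B_y$. By the FKG inequality, $\psi\le m_{W\cup B_y}(o)$. Therefore
\[
g_W(o,y)=\av{\psi;\varphi}^W=\big\langle(\psi-m_W(o))(\varphi+\pi(r))\big\rangle^W\le2\pi(r)\,I_W(o;B_y).
\]
By \eqref{eq:hyper} and \eqref{eq:regular}, $\pi(r)\le C\sqrt{G(y_3)}$, which gives the first inequality. The second follows from \eqref{eq:far}, since $\dist(0,B_y)\ge|y|/2$.
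\end{proof}

\begin{lemma}\label{lem:lift}
There is an integer $K'\ge K$ such that, for all $L\ge3$, the box
\[
R_L:=\{y\in\bbZ^3:\ L<y_3\le KL,\ |y_1|,|y_2|\le K'L\}
\]
satisfies $\sum_{y\in R_L}g_W(o,y)\ge c\sqrt{G(L)}$.
\end{lemma}

\begin{proof}
Let $\Sigma:=\{u:u_3=1\}$ and $z\ge2$. Pinning $\Sigma$ raises the wall by one layer, so
\[
m(z-1)-m(z)=I_W(ze_3;\Sigma)=I_W(ze_3;\Sigma\cap\gL_N)+I_{W\cup(\Sigma\cap\gL_N)}(ze_3;\Sigma\setminus\gL_N).
\]
Pin the sites of $\Sigma\cap\gL_N$ one at a time. By Lemma \ref{lem:influence}(a) and (b), the first term on the right is at most $\sum_{u\in\Sigma}g_W(u,ze_3)$. The second is at most $I_\emptyset(ze_3;\gL_N^\complement)$, which tends to $0$ as $N\to\infty$. By invariance under horizontal translations,
\[
m(z-1)-m(z)\le\sum_{y:\,y_3=z}g_W(o,y).
\]
We sum over $L<z\le KL$ and apply Lemma \ref{lem:regular} to get
\[
\sum_{y:\,L<y_3\le KL}g_W(o,y)\ge c\sqrt{G(L)} .
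\]
By Lemma \ref{lem:probe}, the sites outside $R_L$ contribute at most
\[
CKL\sqrt{G(L)}\sum_{w\in\bbZ^2:\,|w|>K'L}|w|^{-3}\le\frac{CK}{K'}\sqrt{G(L)}
\]
to this sum. It suffices to take $K'$ large.
\end{proof}

The Harnack-type inequality is proved by a second moment argument. As in the intersection estimates for random currents \cite{Ai,AD}, the second moment is controlled by $\cB$. We work with the duplicated variables of Lebowitz \cite{Le}.

\begin{lemma}\label{lem:harnack}
There is an integer $M\ge7$ such that, for all $r\ge1$ and all $a\in\bbZ^3$ with $a_3>Mr$,
\[
g_W(o,a)\ge\frac c{|\gL_r|}\sum_{x\in\gL_r(a)}g_W(o,x).
\]
\end{lemma}

\begin{proof}
In this proof we abbreviate
\[
m_x:=m_W(x),\qquad g_x:=g_W(o,x),\qquad S_{xy}:=\av{\sigma_x\sigma_y}^W,\qquad[F]:=\av{\sigma_o;F}^W .
\]
By Griffiths' inequalities, $m_xm_y\le S_{xy}$, and $[F]\ge0$ if $F$ is a product of spins. The GHS inequality reads
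\begin{equation}\label{eq:ghs}
[\sigma_x\sigma_y]\le m_xg_y+m_yg_x .
\end{equation}

Let $\sigma,\sigma'$ be independent samples of $\mu^W$, with joint expectation $\mathbb E$. Put $s:=(\sigma+\sigma')/2$, $t:=(\sigma-\sigma')/2$ and $\tau_x:=\sigma_x\sigma'_x$. For a local function $H$ of $\tau$, define
\[
\nu(H):=2\,\mathbb E(t_at_oH).
\]
In finite volume and given $\tau$, the field $t$ is a zero-field ferromagnet on $\{\tau=-1\}$ and vanishes elsewhere. Hence $\nu(H)\ge0$ when $H\ge0$. For a product of spins $F$, expanding $t_at_o$ gives
\begin{equation}\label{eq:nu}
\nu\big(F(\sigma)F(\sigma')\big)=[\sigma_aF]\,\av{F}^W-[F]\,\av{\sigma_aF}^W .
\end{equation}
In particular $\nu(1)=g_a$, and by \eqref{eq:ghs},
\begin{equation}\label{eq:moment1}
\nu(\tau_x)\le m_x^2\,g_a-g_W(a,x)\,g_x .
\end{equation}

For the second moment, a similar expansion gives
\begin{align*}
8\,\mathbb E(t_at_os_xs_y)={}&[\sigma_a\sigma_x\sigma_y]-m_a[\sigma_x\sigma_y]+g_aS_{xy}\\
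&+m_y[\sigma_a\sigma_x]+m_x[\sigma_a\sigma_y]-g_yS_{ax}-g_xS_{ay}.
\end{align*}
By Lebowitz's inequality \cite{Le}, the left side is at most
\[
8\,\mathbb E(t_at_o)\,\mathbb E(s_xs_y)=2g_a(S_{xy}+m_xm_y)\le4g_aS_{xy}.
\]
We drop the nonnegative terms $m_y[\sigma_a\sigma_x]$ and $m_x[\sigma_a\sigma_y]$, and bound $m_a[\sigma_x\sigma_y]$ by \eqref{eq:ghs}. Together with \eqref{eq:nu}, this yields
\begin{equation}\label{eq:moment2}
\nu(\tau_x\tau_y)\le S_{xy}\,[\sigma_a\sigma_x\sigma_y]\le S_{xy}\big(3g_aS_{xy}+2g_xS_{ay}+2g_yS_{ax}\big).
\end{equation}

From now on $x,y\in\gL_r(a)$. By \eqref{eq:hyper} and \eqref{eq:regular}, we can fix $M$, independently of $r$, so that
\[
m_x^2\le\pi((M-1)r)^2\le\tfrac12G(6r).
\]
By \eqref{eq:mms}, $\av{\sigma_x\sigma_y}\ge G(6r)$. Also $g_W(x,y)\le\av{\sigma_x\sigma_y}\le S_{xy}$. It follows that
\begin{equation}\label{eq:local}
g_W(a,x)\ge\tfrac12G(6r)\qquad\text{and}\qquad S_{xy}\le2\av{\sigma_x\sigma_y}.
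\end{equation}

Let $V:=|\gL_r|$, $\Theta:=\sum_{x\in\gL_r(a)}g_x$ and $H:=\sum_{x\in\gL_r(a)}\tau_x$. If $Vg_a\ge\Theta/2$, there is nothing to prove. Otherwise, \eqref{eq:moment1} and \eqref{eq:local} give
\[
-\nu(H)\ge\tfrac12G(6r)(\Theta-Vg_a)\ge\tfrac14G(6r)\,\Theta .
\]
By \eqref{eq:local} and the Cauchy--Schwarz inequality, both $\sum_yS_{xy}^2$ and $\sum_yS_{xy}S_{ay}$ are at most $4\cB(2r)$. Hence \eqref{eq:moment2} gives
\[
\nu(H^2)\le4\cB(2r)(3Vg_a+4\Theta)\le22\,\cB(2r)\,\Theta\le CV\,G(6r)^2\,\Theta,
\]
where the last step uses \eqref{eq:hyper} and \eqref{eq:regular}. Since $\nu$ is positive, $\nu(H)^2\le\nu(1)\nu(H^2)$. We conclude that $g_a=\nu(1)\ge c\,\Theta/V$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:perp}}
We have $g_W(o,o)>0$, so Lemma \ref{lem:influence}(c) shows that $g_W(o,y)>0$ for every $y\notin W$. We may therefore assume that $y_3>4M$. The upper bound is contained in Lemma \ref{lem:probe}.

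For the lower bound, let $L:=y_3-1$, so that $y\in R_L$. Put $k:=\lfloor L/(4M)\rfloor\ge1$ and
\[
\bar g(a):=\sum_{x\in\gL_k(a)}g_W(o,x).
\]
Let $a,a'\in R_L$ with $|a-a'|\le k$. Every $x\in\gL_k(a')$ satisfies $x_3>L-k\ge3Mk$ and $\gL_k(a)\subset\gL_{3k}(x)$. Thus Lemma \ref{lem:harnack}, with $r=3k$, gives
\begin{equation}\label{eq:chain}
g_W(o,x)\ge ck^{-3}\,\bar g(a)\qquad\text{for all }x\in\gL_k(a').
\end{equation}
Summing over $x$, we get $\bar g(a')\ge c\,\bar g(a)$.

Since $k\ge L/(8M)$, the box $R_L$ is covered by a bounded number of boxes $\gL_k(a)$ with $a\in R_L$. By Lemma \ref{lem:lift}, one of them has $\bar g(a)\ge c\sqrt{G(L)}$. Its center can be joined to $y$ inside $R_L$ by a bounded number of steps of length at most $k$. Hence $\bar g(y)\ge c\sqrt{G(L)}\ge c\sqrt{G(y_3)}$. Taking $a=a'=x=y$ in \eqref{eq:chain} finishes the proof. \qed

\subsection{Proof of Theorem \ref{th:parallel}-(ii)}
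We first consider a point on an axis. Let $k\ge1$ and $y:=(k,0,k)$, and let $\vartheta$ be the reflection in the plane $\{w_1=k/2\}$. This reflection preserves $W$, so $\mu^W$ is reflection positive for it, as in the proof of Lemma \ref{lem:gradient}. The Cauchy--Schwarz inequality, applied to the centered spins at $o$ and $\vartheta y$, gives
\[
g_W(o,y)^2\le g_W(o,\vartheta o)\,g_W(\vartheta y,y)\le g_W(o,o+ke_1)\,G(k).
\]
By Proposition \ref{prop:perp}, the left side is at least $ck^{-6}G(k)$. Therefore
\begin{equation}\label{eq:axis}
g_W(o,o+ke_1)\ge ck^{-6}.
\end{equation}

For general $x$, we may assume by symmetry that $x_1\ge x_2\ge0$. The Messager--Miracle-Sol\'e inequality \cite{MMS,He} remains valid in a nonnegative field which is invariant under the reflection. Thus, if $\vartheta'$ is the reflection in a plane $\{w_1-w_2=j\}$ with $j\in\bbZ$, and $u,v$ lie on the same side of this plane, then $\av{\sigma_u\sigma_v}^W\ge\av{\sigma_u\sigma_{\vartheta'v}}^W$. As $m_W(v)=m_W(\vartheta'v)$, the same inequality holds for $g_W$. The choice $j=x_1-x_2+1$ gives
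\[
g_W(o,o+x)\ge g_W(o,o+x+e_1-e_2).
\]
After $x_2$ such steps we reach $o+(x_1+x_2)e_1$, and \eqref{eq:axis} applies with $k=x_1+x_2\le2|x|$. \qed

\begin{rem}\label{rem:variants}
By Lemma \ref{lem:influence}(c), Theorem \ref{th:parallel} holds for two sites at any fixed heights, with constants depending on these heights. Next, add arbitrary fields with values in $[0,\infty]$ in the layers $1,\dots,k$. By the GHS inequality, the truncated correlation of two sites at height $k+1$ lies between $g_{W+ke_3}$ and $g_W$. It therefore still decays with exponent $6$. Finally, the argument in \eqref{eq:final} applies to the wall $\{w:w\cdot\bn\le0\}$ for any unit vector $\bn$, so the upper bound holds for walls of every orientation.
\end{rem}

\section{Theorem \ref{th:casimir}: the effect of a second wall}\label{sec:casimir}

We first express the force as an influence. For this we use the site-by-site formula for the free energy, which is the basis of the sequential cavity method of Gamarnik and Katz \cite{GK}. Order $\bbZ^3$ lexicographically, comparing third coordinates first. Let $P_u$ be the set of sites which precede $u$, and let $P:=P_o$. Then
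\begin{equation}\label{eq:past}
W\subset P\subset P':=(W+e_3)\setminus\{o\}.
\end{equation}

\begin{lemma}\label{lem:force}
For all $L\ge2$ we have $\frac\kappa2\,\delta(L-1)\le-\cF(L)\le\delta(L)$.
\end{lemma}

\begin{proof}
By \eqref{def:mu}, $1/Z_\gL$ is the probability under $\mu^+_\gL$ that all spins equal $+1$. Revealing them in lexicographic order,
\[
\log Z_\gL=-\sum_{u\in\gL}\log\frac{1+m_{\gL^\complement\cup P_u}(u)}2 .
\]
Each term is at most $\log2$ in absolute value. Take $\gL=S_{N,L}$, and let $u\in\gL$ satisfy $|u_1|,|u_2|\le N-n$. Put $k:=L-u_3+1$. After translation by $o-u$, the set $\gL^\complement\cup P_u$ contains $P\cup U_k$ and is contained in $P\cup U_k\cup\gL_n(o)^\complement$. By the definition of $\mu^A$, the magnetization at $o$ for the larger set tends to $m_{P\cup U_k}(o)$ as $n\to\infty$. We let $N\to\infty$ and then $n\to\infty$, and argue in the same way for $\gL=\gL_N$. This gives
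\[
f_L=-\sum_{k=1}^L\log\frac{1+m_{P\cup U_k}(o)}2,\qquad f=-\log\frac{1+m_P(o)}2 .
\]
Consequently
\[
-\cF(L)=\log\frac{1+m_{P\cup U_L}(o)}{1+m_P(o)}\in\big[\tfrac12I_P(o;U_L),\,I_P(o;U_L)\big].
\]
By \eqref{eq:past} and Lemma \ref{lem:influence}(a), $I_P(o;U_L)\le I_W(o;U_L)=\delta(L)$. Using also Lemma \ref{lem:influence}(c),
\[
I_P(o;U_L)\ge I_{P'}(o;U_L)\ge\kappa I_{P'}(2e_3;U_L)\ge\kappa I_{W+e_3}(2e_3;U_L)=\kappa\,\delta(L-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:casimir}]
By Lemma \ref{lem:force}, it suffices to estimate $\delta(L)=I_W(o;U_L)$ for $L\ge1$. The upper bound $\delta(L)\le CL^{-3}$ is a case of \eqref{eq:far}. For the lower bound, let $y:=(2L+2)e_3$. Then $B_y\subset U_L$. By Lemma \ref{lem:probe} and Proposition \ref{prop:perp},
\[
\delta(L)\ge I_W(o;B_y)\ge\frac{c\,g_W(o,y)}{\sqrt{G(y_3)}}\ge cL^{-3}.\qedhere
\]
\end{proof}

\end{document}
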